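\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm,fullpage,titlesec}
\def\bC{{\bf C}}
\def\zero{{\bf 0}}
\def\one{{\bf 1}}
\theoremstyle{plain}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thm1}{Theorem 1}
\newtheorem*{thm2}{Theorem 2}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\titleformat{\section}{\normalfont\bfseries}{\S\thesection.}{1em}{}

\begin{document}

\centerline{\bf Wandering Domains without Periodic Domains in Complex Dimension 2}
\bigskip

\setcounter{section}{-1}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\section{Introduction}

For a polynomial in one complex variable, stable behavior can always be traced to a periodic point. The filled Julia set of $z^2$ has interior because of a sink, and that of $z+z^2$ has interior because of a parabolic point. The classification of periodic Fatou components and the absence of wandering ones make this a general rule.

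\begin{theorem*}[{[Mi, Su]}]
If the filled Julia set of a polynomial has nonempty interior, then the interior has a periodic component, and the polynomial has a cycle which is not repelling.
\end{theorem*}

We ask whether this rule holds for the H\'enon maps $F(x,y)=(p(x)-by,x)$ of $\bC^2$, where $p$ has degree $d\ge2$ and the Jacobian satisfies $0<|b|<1$. Let $K^+$ be the set of points with bounded forward orbit. The familiar components of its interior are the basins of sinks, of rotational disks and annuli [BS], and of semi-parabolic points. The implosion of the last kind is the subject of Bedford, Smillie and Ueda [BSU]. Each of these components is accompanied by an invariant measure with no positive Lyapunov exponent.

Berger and Biebler [BB] showed that there can also be wandering components. Their maps lie in the Newhouse domain, where maps with sinks are dense, and their construction gives no control of the remaining cycles or components. So it leaves open whether a wandering component can exist on its own. We show that it can, and that both conclusions of the theorem above fail in dimension two.

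\begin{thmA}
For every $d\ge 3207$ and every sufficiently small $b\ne0$ there is a H\'enon map $F$ of degree $d$ and Jacobian $b$ with the following properties.
\begin{enumerate}
\item[(i)] Every ergodic invariant probability measure has one positive and one negative Lyapunov exponent. In particular, every periodic point is a saddle.
\item[(ii)] The interior of $K^+$ is nonempty, and all of its components are wandering.
\end{enumerate}
\end{thmA}

The maps belong to a family
$$F_{\delta,\tau}(x,y)=\bigl(\delta^{-1}h(x)-\delta^2y,\ x\bigr),\eqno(0.1)$$
where $h=h_{\delta,\tau}$ is a polynomial of degree $d$ depending holomorphically on a small number $\delta$ and on a parameter $\tau$ in a disk $D$. We will construct $h$ and $D$ so that the next two results hold.

\begin{thm1}
For all small $\delta\ne0$ and all $\tau\in D$, the set $K^+(F_{\delta,\tau})$ has nonempty interior.
\end{thm1}

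\begin{thm2}
There are sets $E_\delta\subset D$, whose area tends to $0$ with $\delta$, such that for $\tau\in D-E_\delta$ every ergodic invariant probability measure of $F_{\delta,\tau}$ has a positive Lyapunov exponent.
\end{thm2}

To pass from these to Theorem A we use the classification of Lyubich and Peters, whose recurrent case is due to Bedford and Smillie.

\begin{theorem*}[{[BS, LP]}]
Let $F$ be a composition of H\'enon maps, of degree $d$ and with Jacobian of modulus less than $d^{-2}$. In an invariant component of the interior of $K^+$, all orbits converge to an attracting fixed point, or to an invariant disk or annulus on which $F$ is conjugate to an irrational rotation, or to a fixed point with an eigenvalue $1$.
\end{theorem*}

\noindent{\bf Proof of Theorem A.} Choose $\delta$ with $\delta^2=b$, and choose $\tau\in D-E_\delta$. The two exponents of an ergodic measure have sum $\log|b|<0$, so Theorem 2 gives (i). By Theorem 1 the interior of $K^+$ is nonempty. If a component had period $k$, the classification applied to $F^k$ would give a cycle which is not a saddle, or a circle on which $F^k$ is analytically conjugate to a rotation. The invariant measure on the orbit of such a circle has a zero exponent. Both possibilities contradict (i). \qed
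\medskip

Here is the idea of the construction. The map has two saddle fixed points, both with multipliers $\delta^{-1}$ and $\delta^3$, and a heteroclinic tangency between them. An orbit which spends about $M$ steps near the first saddle reaches the tangency with a displacement of order $\delta^{3M}$. This is the displacement needed to spend about $3M$ steps near the second saddle. Finitely many conditions on $h$ make the two agree so closely that an open set of orbits repeats the circuit forever, with $M$ increasing by one each time. This gives Theorem 1.

For Theorem 2 we must control all the other orbits in $\bC^2$. Those which follow the circuit for a finite time and then leave it can produce secondary tangencies, and these can produce sinks. We show that this happens for few values of $\tau$. The margin is limited, because the positions to be avoided accumulate on the boundary of a disk. At resolution $\epsilon$ we will count about $\epsilon^{-3/2}$ configurations, each of which excludes an area of about $\epsilon^{9/5}$.

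Several ingredients come from earlier work. Wandering domains which follow a chain of tangencies were introduced by Colli and Vargas [CV] and developed in [KS, BB]. There the chain is built by infinitely many perturbations near a thick horseshoe. Peters and Vivas [PV] used a resonance between multipliers to obtain wandering Fatou disks for skew products. The first polynomial maps of $\bC^2$ with wandering domains [ABDPR] are not invertible and have a parabolic point. Our coding of orbits is the anti-integrable limit of [AA]. The treatment of a passage near a saddle as a boundary value problem is Shilnikov's (see [GS]). Exclusion of parameters goes back to [J, BC], and to [PT] for tangencies of thin Cantor sets.

The method has limits. It says nothing about low degrees or about Jacobians near the unit circle, and it gives no uniform lower bound for the positive exponents. We have not tried to reduce the number 3207.

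\section{Itineraries and passages near a saddle.}

We first choose the polynomial corresponding to $\delta=0$. Fix $d\ge3207$.

\begin{lemma}
There are distinct numbers $0,1,a,c,g,s$, a number $\gamma\ne0$, and polynomials $h_\tau=h_0+\tau\dot h$ of degree $d$, with the following properties for small $\tau$. Put $\beta=\gamma^9(1-g)/g$ and $B=\beta\gamma^9$.
\begin{enumerate}
\item[(i)] We have $h_\tau(x)=x-r+O((x-r)^{800})$ for $r=0,1,g$, and $h_\tau(x)=\gamma(x-s)+O((x-s)^{800})$. Also $h_\tau(a)=0$, $h_\tau'(a)=\beta$, and $h_\tau(x)=A(x-c)^2+O((x-c)^3)$ with $A=A(\tau)\ne0$. All roots other than $c$ are simple.
\item[(ii)] Let $r,r'$ be roots, and let $f\in\{0,s,c\}$. Each of the sums
$$\frac{r-1}{\beta}+\frac{r'-s}{\gamma^l}\ \ (0\le l\le8),\qquad \frac{r-1}{\beta}+\frac{r'}{\gamma^9},\qquad \frac{r-f}{\beta\gamma^l}+\frac{r'-1}{\gamma^9}\ \ (0\le l\le 9)$$
is nonzero when both its terms are nonzero, except for the second sum with $r=r'=g$.
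\item[(iii)] Let $\Gamma$ be the set of functions $\omega(\tau)=AB^2(r-1)/\gamma^9$, where $r\ne1$ is a root. Let $\Gamma^*$ be the set of functions $\omega^*(\tau)=AB^2(r-f)/\Pi$, where $f\in\{0,1,a,c,g,s\}$, $r\ne f$ is a root, and $\Pi\in\{1,\beta,\beta\gamma,\dots,\beta\gamma^9\}$. Then at $\tau=0$ we have $d\omega/d\tau\ne0$ and $\omega^{2^p}\ne\omega^*$ for all $\omega\in\Gamma$, $\omega^*\in\Gamma^*$ and $p\ge1$.
\end{enumerate}
\end{lemma}

\noindent{\it Proof.} Given $v=(a,c,g,s,\gamma,A)$, the expansions in (i) prescribe 3205 Taylor coefficients. The solutions of degree at most $d$ have the form $h_*+h_{**}q$, where $h_{**}$ has degree 3205 and vanishes only at the six given points, and $q$ is arbitrary of degree at most $d-3205\ge2$. Prescribing $k\le2$ further roots imposes $k$ independent conditions on $q$. Prescribing a further double root imposes two. By counting dimensions, we see that almost every pair $(v,q)$ gives a polynomial of degree $d$ with no further multiple root, for which $v$ and any two further roots satisfy no nontrivial algebraic relation with integer coefficients. Let $h_0$ be such a polynomial.

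The relation $\omega^{2^p}=\omega^*$ is nontrivial, as its two sides have different degrees in $A$. In (ii) the two terms have different degrees in $\gamma$, except in the second sum and in the third with $l=0$. Up to a factor these two sums are
$$(r-1)g+r'(1-g)\qquad{\rm and}\qquad (r-f)g+(r'-1)(1-g).$$
Suppose that one of them vanishes identically, and set $g=0$. In the first case we find $r'\in\{0,g\}$, hence $r'=g$ and then $r=g$. In the second we find $r'=1$, which is excluded. This proves (ii).

Now fix $a,c,g,s,\gamma$ and let $A$ and $q$ vary. On this affine space each $\omega\in\Gamma$ has nonzero differential at $h_0$: vary $A$ if $r$ is one of the six given roots, and vary $q$ otherwise. Choose a direction $\dot h$ outside the kernels of these differentials. \qed
\medskip

Let $D_0$ be a small disk about $\tau=0$. We fix holomorphic logarithms on $2D_0$ of the functions in $\Gamma\cup\Gamma^*$. By (iii) we may assume that, for some $c_0>0$,
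$$|\log\omega(\tau)-\log\omega(\tilde\tau)|\ge c_0|\tau-\tilde\tau|\qquad(\omega\in\Gamma,\ \ \tau,\tilde\tau\in D_0).\eqno(1.1)$$
Throughout, $\delta$ is small. The constants $C$, and those implicit in $O(\cdot)$, do not depend on $\delta$, on $\tau$, or on the orbit or word under consideration. When an error term is holomorphic on a fixed domain, Cauchy's inequality gives the same bound for its derivatives on a smaller domain. We use this without comment.

An orbit of (0.1) has the form $(x_n,x_{n-1})$, where
$$h(x_n)=\delta x_{n+1}+\delta^3x_{n-1}.\eqno(1.2)$$
We consider polynomials $h$ of degree $d$ near $h_0$ which satisfy
$$h(x)=(\delta+\delta^3)r+(1+\delta^4)(x-r)+O((x-r)^{800}),\qquad r=0,1.\eqno(1.3)$$
Then $(0,0)$ and $(1,1)$ are fixed points with multipliers $\delta^{-1}$ and $\delta^3$. Fix a large $R$. Taking the supremum over $n$ in (1.2) shows that a bounded two-sided solution satisfies $|x_n|<R$. Hence $h(x_n)=O(\delta)$, and $x_n$ is near a root $r_n$ of $h_\tau$. We call $r_n$ the {\sl letter} at time $n$, and $(r_n)$ the {\sl itinerary}. The letters other than $c$ are {\sl regular}. If $h=h_\tau+O(\delta)$, then $x_n-r_n$ is $O(\delta)$ for regular letters and $O(\delta^{1/2})$ for the letter $c$. Inside words we write the letters $0,1$ as $\zero,\one$.

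At a regular letter, (1.2) can be written as $x_n=h^{-1}(\delta x_{n+1}+\delta^3x_{n-1})$ with the appropriate branch of $h^{-1}$. These equations define a contraction of ratio $O(\delta)$ in the supremum norm. So for a word $w=w_1\cdots w_m$ of regular letters, and for $|x|,|y|<2R$, there is a unique solution with $x_0=x$, $x_{m+1}=y$ and letter $w_l$ at time $l$. We put $P_w(x,y)=\delta x_1$. Likewise we put $Q_w(x,y)=\delta^3x_{-1}$ for the solution with $x_0=x$, $x_{-m-1}=y$ and letter $w_l$ at time $-l$. For an infinite word there is no variable $y$. These functions are holomorphic in all variables, including $\delta$ at $\delta=0$.

\begin{lemma}
Let $h=h_\tau+O(\delta)$. Suppose that $w=w_1\cdots w_m$ consists of at most $20$ pieces, each a single regular letter or a power of $\zero$ or of $\one$. Put $\Pi=\prod h_\tau'(w_l)$. Then
$$\partial_yP_w=\delta^{m+1}\Pi^{-1}(1+O(\delta)),\qquad \partial_yQ_w=\delta^{3(m+1)}\Pi^{-1}(1+O(\delta)).$$
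\end{lemma}

\noindent{\it Proof.} By Cramer's rule, $\partial_yP_w$ is $\delta^{m+1}$ divided by the determinant of the tridiagonal matrix with diagonal entries $h'(x_l)$ and off-diagonal entries $-\delta$ and $-\delta^3$. This determinant is $\prod q_l$, where $q_1=h'(x_1)$ and $q_l=h'(x_l)-\delta^4/q_{l-1}$. We have $q_l=h_\tau'(w_l)+O(\delta)$.

Consider a power of $r\in\{0,1\}$. At distance $k$ from its complement, the contraction gives $|x_l-r|\le(C|\delta|)^k$. Since
$$q_l-1=(h'(x_l)-1-\delta^4)+\delta^4(q_{l-1}-1)/q_{l-1},$$
the sum of $|q_l-1|$ over this power is $O(\delta)$. So the determinant is $\Pi(1+O(\delta))$. The proof for $Q_w$ is the same. \qed
\medskip

We also need a much more accurate description of a passage of length $m$ near a fixed point. To high order, it depends holomorphically on $t=\delta^{m+1}$.

\begin{lemma}
For $r\in\{0,1\}$ there are functions $U_r(x,y,t)$ and $V_r(x,y,t)$, holomorphic in $|x|,|y|<2R$, in $(t,\delta)$ near $(0,0)$, and in $h$ subject to (1.3), with the following properties.
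\begin{enumerate}
\item[(i)] If $m\ge0$ and $t=\delta^{m+1}$, the solution with word $r^m$, $x_0=x$ and $x_{m+1}=y$ satisfies $\delta x_1=U_r+O(t^{100})$ and $\delta^3x_m=V_r+O(t^{100})$.
\item[(ii)] $U_r$ is a function of $x$ plus a multiple of $t$, and $V_r$ is a function of $y$ plus a multiple of $t^3$.
\item[(iii)] At $\delta=0$ we have $U_r=t\xi$ and $V_r=t^3\eta$, where $x-r=t\xi+\eta$ and $y-r=\xi+t^3\eta$.
\end{enumerate}
\end{lemma}

\noindent{\it Proof.} In terms of $u_l=x_l-r$, equation (1.2) is
$$\delta u_{l+1}+\delta^3u_{l-1}-(1+\delta^4)u_l=\phi(u_l),$$
where the polynomial $\phi$ vanishes to order 800. We look for an approximate solution
$$u_l=\Psi(\delta^{m+1-l}\xi,\delta^{3l}\eta),\qquad \Psi(\xi,\eta)=\xi+\eta+\psi(\xi,\eta).$$
The left side of the equation multiplies the monomial $\xi^i\eta^j$ of $\Psi$ by $\delta^{1-i+3j}+\delta^{3+i-3j}-1-\delta^4$. This multiplier vanishes for $\xi$ and for $\eta$. It has modulus at least $\frac12|\delta|^{-400}$ on the set $I=\{i+j\ge800,\ \min(i,j)<100\}$.

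Work in the Banach algebra of power series converging absolutely on the closed bidisk of radius $40R$. Let $T$ be the operator which deletes the monomials outside $I$ and divides the others by their multipliers. Then $\psi=T\phi(\xi+\eta+\psi)$ has a unique small solution. It is $O(\delta^{400})$ and holomorphic in $(\delta,\phi)$. The deleted part of $\phi(\Psi)$ is bounded and divisible by $(\xi\eta)^{100}$. So $u_l$ satisfies the equations for $1\le l\le m$ up to $O(t^{100})$. By contraction, it is within $O(t^{100})$ of the true solution with the same boundary values.

For $t$ in a fixed small disk we solve $x-r=\Psi(t\xi,\eta)$ and $y-r=\Psi(\xi,t^3\eta)$ for $(\xi,\eta)$. The approximate solution then gives
$$\delta u_1=t\xi+\delta^4\eta+\delta\psi(t\xi/\delta,\delta^3\eta),\qquad \delta^3u_m=\delta^4\xi+t^3\eta+\delta^3\psi(\delta\xi,t^3\eta/\delta^3).$$
The terms containing $\psi$ are holomorphic and $O(\delta^{400})$ for $|t|\le2|\delta|$. Replace them by their Taylor polynomials of degree 99 in $t$. The coefficients are holomorphic at $\delta=0$ and vanish there, and the error is $O(t^{100})$ for $|t|\le|\delta|$. Adding $\delta r$ and $\delta^3r$, we obtain $U_r$ and $V_r$. For (ii), note that $\eta$ is a function of $x$ modulo $t$, and $\xi$ is a function of $y$ modulo $t^3$. \qed

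\section{A resonant tangency and the interior of $K^+$.}

For $M\ge10$ we define the words
$$W_M=a\,\one^{3M-2}\,g\,\zero^{M-9}\,s^9,\qquad S_M=s^9\,\zero^{M-10}\,g\,\one^\infty,$$
and we put $W_\infty=a\,\one^\infty$ and $S_\infty=s^9\zero^\infty$. Starting from a letter $c$, the words $W$ will be read forward and the words $S$ backward. The word $W_M$ has length $4M$. The letter $g$ is in position $3M$ of $W_M$ and in position $M$ of $S_M$. Read backward, $W_M$ agrees with $S_{M+1}$ except in its last position, $4M$. Our open set of bounded orbits will follow the itinerary $c\,W_M\,c\,W_{M+1}\,c\cdots$.

\begin{proposition}
After shrinking $D_0$, there are polynomials $h=h_{\delta,\tau}=h_\tau+O(\delta)$ satisfying (1.3), and points $z_M$ for $10\le M\le\infty$, all holomorphic in $(\delta,\tau)$, such that $z_\infty=c+O(\delta)$, $z_M=z_\infty+O(\delta^{3M})$, and
$$h(x)-P_{W_M}(x,z_{M+1})-Q_{S_M}(x)=A_M(x)(x-z_M)^2+\sigma_M(x)\eqno(2.1)$$
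on a fixed neighborhood of $c$. Here $A_M$ and $\sigma_M$ are holomorphic, $A_M(x)=A+O(\delta)+O(x-c)$, $\sigma_M=O(\delta^{8M+20})$, and $\sigma_\infty=0$.
\end{proposition}

\noindent{\it Proof.} Put $H=h-P_{W_\infty}-Q_{S_\infty}$ and $t=\delta^{M-9}$. We first show, for any $h$ near $h_0$ satisfying (1.3), that
$$h(x)-P_{W_M}(x,y)-Q_{S_M}(x)=H(x)-\delta^{27}t^3G(x,y,t)+O(t^{100}),\eqno(2.2)$$
where $G$ is independent of $M$ and holomorphic in all variables near $t=\delta=0$.

The passage $\zero^{M-10}$ in $S_M$ has parameter $t$. The two passages in $W_M$ have parameters $\delta^{26}t^3$ and $\delta t$. Replace each of these passages by the functions of Lemma 1.3. What remains is a finite system of equations for the values at the letters $a,g,s$. It is a contraction, so its solution is holomorphic in $(x,y,t,\delta,h)$ and is within $O(t^{100})$ of the true one. Letting $M\to\infty$, we see that for $t=0$ this system gives $P_{W_\infty}$ and $Q_{S_\infty}$.

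By Lemma 1.3(ii), $t$ enters the equations at the nine letters $s$ of $S_M$ only through a multiple of $t^3$ in the equation at time $-9$. By Cramer's rule its effect on $\delta^3x_{-1}$ carries a further factor $\delta^{27}$. In the same way, $t$ enters the equation at the letter $a$ only through a multiple of $\delta^{26}t^3$, and its effect on $\delta x_1$ carries a further factor $\delta$. This proves (2.2).

Let $z_\infty$ be the critical point of $H$ near $c$. Comparing coefficients, we find a unique formal series $z(t)=z_\infty+\delta^{27}t^3\zeta(t)$ such that
$$H'(z(t))=\delta^{27}t^3\,\partial_xG(z(t),z(\delta t),t).$$
The coefficients of $\zeta$ are holomorphic in $(\delta,h)$. We may then write
$$H(z(t))-\delta^{27}t^3G(z(t),z(\delta t),t)=H(z_\infty)-\delta^{27}t^3\sum_{k\ge0}G_kt^k,$$
with $G_k$ holomorphic in $(\delta,h)$. We will arrange that
$$H(z_\infty)=G_0=G_1=\cdots=G_{96}=0.\eqno(2.3)$$

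Define $h$ by adding to $h_\tau$ the polynomial of degree less than 3205 which makes the following changes to the prescribed Taylor coefficients. At $0$ and $1$ it produces (1.3). At $c$ it adds a constant $\lambda_*$. At $g$ it adds $\sum_{l=0}^{96}\lambda_l(x-g)^l$. At $a$ and $s$ it changes nothing.

Set $\delta=0$. Then $H(z_\infty)=\lambda_*$. Let $\hat g$ be the root of $h$ near $g$, and let $\hat x(t)$ be the value at the letter $g$ of $S_M$. By Lemma 1.3(iii) we have $h(\hat x)=t\xi$ and $\eta=\hat x-h(\hat x)$. The computation which gave (2.2) now yields
$$\sum G_kt^k=\frac{\hat g-1}{\beta}+\frac{\hat x-h(\hat x)}{\gamma^9}+O(t^{100}).$$
When all the $\lambda$'s vanish, $\hat x=g+st+O(t^2)$ and $\hat x-h(\hat x)=g+O(t^{800})$. So (2.3) holds, by the definition of $\beta$. At this point the derivative of the series with respect to $\lambda_0$ has constant term
$$-\beta^{-1}-\gamma^{-9}=-\gamma^{-9}/(1-g)\ne0.$$
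For $l\ge1$, its derivative with respect to $\lambda_l$ begins with $-\gamma^{-9}s^lt^l$. Thus the Jacobian matrix of (2.3) is triangular and invertible. The Implicit Function Theorem gives a solution $\lambda(\delta,\tau)=O(\delta)$.

Let $z_M$ be the value at $t=\delta^{M-9}$ of the Taylor polynomial of degree 99 of $z(t)$. The left side of (2.1) and its derivative are $O(t^{100})$ at $x=z_M$. We take $\sigma_M$ to be its Taylor polynomial of degree one at that point. Finally, $|t|^{100}\le|\delta|^{92}|t|^8=|\delta|^{8M+20}$. \qed
\medskip

From now on $h$ is this polynomial. The case $M=\infty$ of (2.1) expresses a quadratic tangency between the unstable manifold of $(0,0)$ and the stable manifold of $(1,1)$.

Suppose that a solution has the letter $c$ at time $n$, that the next $i-1\le4M$ letters follow $W_M$, and that the preceding $j-1$ letters follow $S_M$. We allow $M=\infty$. Let $y^+$ and $y^-$ be the values, in positions $i$ and $-j$, of the solutions which define $P_{W_M}(x_n,z_{M+1})$ and $Q_{S_M}(x_n)$. By (2.1) and Lemma 1.2, equation (1.2) at time $n$ is equivalent to
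$$A_M(x_n)(x_n-z_M)^2+\sigma_M(x_n)=\delta^i(x_{n+i}-y^+)\alpha^++\delta^{3j}(x_{n-j}-y^-)\alpha^-.\eqno(2.4)$$
Here $y^\pm=f^\pm+O(\delta)$, where $f^+$ is the $i$th letter of $W_Mc$ and $f^-$ is the $j$th letter of $S_M$. Also $\alpha^\pm=(1+O(\delta))/\Pi^\pm$, where $\Pi^\pm$ is the product of $h_\tau'$ over the $i-1$, respectively $j-1$, intermediate letters. All these functions are holomorphic in $x_n,x_{n+i},x_{n-j}$ and $\tau$.

When $i=4M+1$ we have $y^+=z_{M+1}$ and $\Pi^+=B$. In this case we rescale by setting
$$\theta_M=\frac{\delta^{4M+5}}{AB},\qquad X=\frac{x_n-z_M}{\theta_M},\qquad X'=\frac{x_{n+i}-z_{M+1}}{\theta_{M+1}}.$$
Dividing (2.4) by $A\theta_M^2$, we get
$$e_0X^2=e_1X'+Y-\sigma,\qquad Y=AB^2\delta^{3j-8M-10}(x_{n-j}-y^-)\alpha^-,\eqno(2.5)$$
where $e_0=1+O(\delta)+O(x_n-c)$, $e_1=1+O(\delta)$ and $\sigma=O(\delta^{10})$. If $j=3M+4$, then $Y=O(\delta^{M+2})$, and the return map is close to $X'=X^2$.
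\medskip

\noindent{\it Proof of Theorem 1.} Say that a solution is {\sl trapped at level} $M$ at time $n$ if $|X|\le1/2$, the preceding $3M+3$ letters follow $S_M$, and $|x_{n-3M-4}|<R$. Regard $x_{n+4M+1}$, or equivalently $X'$, as an unknown. The map $X'\mapsto(e_0X^2-Y+\sigma)/e_1$ sends $\{|X'|\le1/2\}$ into $\{|X'|\le1/3\}$, so it has a fixed point. Insert the solution with word $W_M$ between the times $n$ and $n+4M+1$. By (2.5), equation (1.2) holds at time $n$ too, so we have found the actual continuation of the orbit. Since $3(M+1)+3<4M$, it is trapped at level $M+1$ at time $n+4M+1$. By induction the forward orbit is bounded.

Let $w$ consist of the first $3M+3$ letters of $S_M$. We have shown that $K^+$ contains the points $(x,\delta^{-3}Q_w(x,y))$ with $|x-z_M|<|\theta_M|/2$ and $|y|<R$. They form an open set, because $\partial_yQ_w\ne0$. \qed

\section{Critical times and comparison of orbits.}

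A bounded two-sided solution of (1.2) is {\sl admissible} if every finite word in its itinerary occurs infinitely often in both directions. In this section all orbits are admissible. A time $n$ is {\sl critical} if $r_n=c$. To each critical time we attach an {\sl index} $M$ and an integer $\nu$, as follows.

Let $i_1$ be the first position where the letters after $n$ differ from $W_\infty$, and $j_1$ the first position where the letters before $n$ differ from $S_\infty$. The index is $\infty$, and $\nu=\min(i_1,3j_1)$, unless
$$j_1\ge10,\qquad i_1=3j_1,\qquad r_{n+i_1}=r_{n-j_1}=g.$$
In this last case the index is $M=j_1$, and we compare with $W_Mc$ and $S_M$ instead. Let $i_2$ and $j_2$ be the first positions of disagreement, with $i_2=\infty$ if there is none, and put $\nu=\min(i_2,3j_2)$.

We call $n$ {\sl resonant} if $M<\infty$ and $\nu>4M+1$. The {\sl window} of $n$ is $[n-j,n+i]$, where
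$$(i,j)=(\nu,\lceil\nu/3\rceil)\ \ \hbox{if $n$ is not resonant},\qquad (i,j)=(4M+1,\min(j_2,3M+4))\ \ \hbox{if $n$ is resonant}.$$
At a regular time we put $i=j=1$. In all cases $j\le i$, and no time in the interior of the window, other than $n$, is critical. Any itinerary with the same letters on this window has the same window, index and resonance type at $n$. At a critical time, (2.4) holds with these values of $M,i,j$.

\begin{lemma}
At every critical time, $|x_n-z_\infty|\le C|\delta|^{i/2}$. If the time is not resonant and has index $M$, then $|x_n-z_M|\ge C^{-1}|\delta|^{i/2}$.
\end{lemma}

\noindent{\it Proof.} Since $3j\ge i$ and $i\le4M+1$, the upper bound follows from (2.4) and $z_M-z_\infty=O(\delta^{3M})$. At a time which is not resonant, the right side of (2.4) is $\delta^i(\kappa+O(\delta^{1/2}))$, where
$$\kappa=\frac{r_{n+i}-f^+}{\Pi^+}+\frac{r_{n-j}-f^-}{\Pi^-},$$
and the second term is omitted unless $3j=i$. By the definition of $\nu$, at least one of the terms present is nonzero. If both are, then $\kappa$ is one of the sums in Lemma 1.1(ii): the first or second if $M=\infty$, and the third if $M<\infty$. The exceptional sum does not occur, by the definition of the index. So $\kappa$ is bounded away from $0$. \qed
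\medskip

Thus cancellation can only take place at resonant times. If $n$ is resonant of index $M$, we call the critical time $n+4M+1$ its {\sl successor}, and we say that the successor has {\sl level} $M+1$. For a resonant time $n$ of index $M$, or a successor $n$ of level $M$, we write $X_n=(x_n-z_M)/\theta_M$. A resonant time of index $M$ is {\sl bad} if
$$|X_n|^2<|\delta|^{M/2}|X_{n+4M+1}|,\eqno(3.1)$$
and {\sl good} otherwise.

Starting from a resonant time $n_0$ and taking successors, we obtain a {\sl chain} $n_0<n_1<\cdots<n_p$ which ends at a time that is not resonant. The chain is finite, since otherwise the word $cW_Mc$ would not recur.

Let $n$ be a successor of level $M$. The letters before it follow $S_M$ for $4M-5$ steps, so (2.4) holds with this $M$ and with $j=3M+4$. If $n$ is resonant, its index is $M$. If not, $i$ is the first position where the following letters differ from $W_Mc$. In the latter case (2.4) gives
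$$X_n^2=\omega^*\delta^{\,i-8M-10}\exp E_n,\qquad \omega^*\in\Gamma^*,\eqno(3.2)$$
with $E_n=O(\delta^{1/2})$. In particular $|X_n|$ is large. Going backward along the chain with (2.5), we find that $|X_n|\ge3/4$ at every successor, and that a resonant successor satisfies
$$X_n^2=X_{n+i}\exp E_n,\qquad E_n=\log\frac{e_1+(Y-\sigma)/X_{n+i}}{e_0}=O(\delta^{1/2}).\eqno(3.3)$$
So a resonant successor is always good.

We choose a logarithm $L_n$ of $X_n$ at each successor, again going backward along the chain. In the cases (3.2) and (3.3), respectively, we put
$$2L_n=\log\omega^*+\log\delta^{\,i-8M-10}+E_n+2\pi\sqrt{-1}\,b_n,\qquad 2L_n=L_{n+i}+E_n+2\pi\sqrt{-1}\,b_n.\eqno(3.4)$$
Here the power of $\delta$ has its principal logarithm, and the {\sl bit} $b_n\in\{0,1\}$ is determined by $\exp L_n=X_n$. The imaginary parts of the $L_n$ are uniformly bounded. At level $M$ we have
$$|L_n|\le CM\log(1/|\delta|).\eqno(3.5)$$
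The {\sl quadrant} of a critical time of index $M$ is the quadrant of $\bC$ containing $x_n-z_M$, with any fixed convention on the axes.

We now compare two admissible orbits $x$ and $\tilde x$, for the same $\delta$ and for parameters $\tau,\tilde\tau\in D_0$. Put $\rho=|\tau-\tilde\tau|$. If the orbits have the same letter at time $n$, put
$$\Delta_n=|(x_n-r_n(\tau))-(\tilde x_n-r_n(\tilde\tau))|.$$
If $n$ is a successor of the same level for both, put $\Lambda_n=|L_n-\tilde L_n|$. Since $x_n-c=(z_M-c)+\theta_M\exp L_n$, where the two terms are $O(\delta)$ and $O(\delta^{1/2})$, we have
$$\Delta_n\le C|\delta|^{1/2}(\Lambda_n+\rho).\eqno(3.6)$$

\begin{lemma}
Suppose that the two orbits have the same letters on the window of $n$.
\begin{enumerate}
\item[(a)] Assume that $n$ is regular, or that it is critical, has the same quadrant for both orbits, and is bad for neither. Then
$$\Delta_n\le C\bigl(|\delta|^{1/3}\rho+|\delta|^{i/3}\Delta^++|\delta|^{j/3}\Delta_{n-j}\bigr),$$
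where $\Delta^+=|\delta|^{1/3}\Lambda_{n+i}$ if $n$ is resonant, and $\Delta^+=\Delta_{n+i}$ otherwise.
\item[(b)] Assume that $n$ is a successor of the same level $M$, with the same bit, for both orbits. Take $j=3M+4$. Then
\begin{align*}
\Lambda_n&\le0.51\,\Lambda_{n+i}+C\bigl(|\delta|^{1/2}\rho+|\delta|^{j/3}\Delta_{n-j}\bigr)&&\hbox{if $n$ is resonant,}\\
\Lambda_n&\le C\bigl(\rho+\Delta_{n+i}+|\delta|^{j/3}\Delta_{n-j}\bigr)&&\hbox{otherwise.}
\end{align*}
\end{enumerate}
\end{lemma}

\noindent{\it Proof.} (a) At a regular time, $x_n-r_n(\tau)$ is a holomorphic function of $(x_{n-1},x_{n+1},\tau)$ of size $O(\delta)$, which gives the inequality. At a critical time put $u=x_n-z_M$. Then $\Delta_n\le|u-\tilde u|+C|\delta|\rho$. Since the quadrants agree,
$$|u-\tilde u|\le|u^2-\tilde u^2|/\max(|u|,|\tilde u|).$$
If $n$ is not resonant, (2.4) gives $|u^2-\tilde u^2|\le C|\delta|^i(\rho+\Delta_n+\Delta_{n+i}+\Delta_{n-j})$. We divide by the lower bound of Lemma 3.1 and absorb the term $\Delta_n$ on the left.

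Suppose that $n$ is resonant. Let $\mu$ be the larger of the two values of $|\delta|^i|x_{n+i}-z_{M+1}|+|\delta|^{3j}$. Then $C^{-1}|\delta|^{8M+10}\le\mu\le C|\delta|^i$. We claim that
$$\max(|u|,|\tilde u|)^2\ge C^{-1}|\delta|^{M/2}\mu.$$
Consider the orbit which realizes $\mu$. If $j=3M+4$, the claim follows from goodness and $|X_{n+i}|\ge3/4$. Otherwise $r_{n-j}\ne1$, so $|Y|$ is comparable to $|\delta|^{3j-8M-10}$. If $|Y|\le4|X_{n+i}|$ we again use goodness. If $|Y|>4|X_{n+i}|$, then (2.5) gives $|X_n|^2\ge|Y|/2$. This proves the claim.

By (2.4) and (3.6),
$$|u^2-\tilde u^2|\le C\mu(\rho+\Delta_n+\Lambda_{n+i})+C|\delta|^{3j}\Delta_{n-j},$$
and therefore
$$|u-\tilde u|\le C|\delta|^{i/2-M/4}(\rho+\Delta_n+\Lambda_{n+i})+C|\delta|^{3j/2-M/4}\Delta_{n-j}.$$
As $i=4M+1\ge41$ and $j>M$, this implies (a).

(b) In (3.3) the term $Y$ is a holomorphic function of size $O(\delta^{M+2})$, and $M+2\ge j/3$. In (3.2) the dependence of $E_n$ on $x_{n-j}$ is smaller still. So in both cases
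$$|E_n-\tilde E_n|\le C\bigl(|\delta|^{1/2}\rho+\Delta_n+\Delta_{n+i}+|\delta|^{j/3}\Delta_{n-j}\bigr),$$
except that in the resonant case the factor $1/X_{n+i}$ contributes a further $C|\delta|\Lambda_{n+i}$. Subtract the equations (3.4) for the two orbits. Then apply (3.6) to $\Delta_n$, and in the resonant case to $\Delta_{n+i}$ as well. \qed
\medskip

It is convenient to give these inequalities a common form. Put $d_n=\Delta_n$ at the times where we use (a), and $d_n=|\delta|^{1/3}\Lambda_n$ at the times where we use (b). We will always use (b) at the successor of a resonant time under consideration. By (3.6),
$$d_n\le C|\delta|^{1/3}\rho+k_n^+d_{n+i}+k_n^-d_{n-j}.\eqno(3.7)$$
Here $k_n^-=C|\delta|^{j/3}$. The coefficient $k_n^+$ is $C|\delta|^{i/3}$ in case (a), and is $0.51$ or $C|\delta|^{1/3}$ in the two cases of (b).

Define the {\sl factor} $\varphi_n$ of a time $n$ to be $0.6$ if $n$ is a successor, $1$ if $n$ lies strictly between a successor and the right end of its window, and $|\delta|^{1/10}$ otherwise. A {\sl weight} is a positive sequence $\varpi$ such that
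$$\varphi_n\le\varpi(n)/\varpi(n-1)\le|\delta|^{-1/10}.$$
Constant sequences are weights. For every weight,
$$k_n^+\frac{\varpi(n)}{\varpi(n+i)}+k_n^-\frac{\varpi(n)}{\varpi(n-j)}\le0.9.\eqno(3.8)$$
Indeed, in the resonant case of (b) the first term is at most $0.51/0.6=0.85$. All the other terms tend to $0$ uniformly with $\delta$, because $1/3>1/10$.

\section{Exclusion of parameters.}

\begin{theorem}
There is a disk $D\subset D_0$ about $0$, independent of $\delta$, with the following property. The parameters $\tau\in D$ for which some admissible orbit has a bad time lie in a set $E_\delta$ whose area tends to $0$ with $\delta$.
\end{theorem}

Fix $M\ge10$ and put $\epsilon=|\delta|^{M/2}$. An {\sl $M$-orbit} is an admissible orbit for which $0$ is a bad time of index $M$, and which has no bad time of smaller index. Every admissible orbit with a bad time is a shift of an $M$-orbit for some $M$.

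Consider an $M$-orbit. Let $0=n_0<n_1<\cdots<n_p$ be the chain of $0$, and let $[-j_0,n_1]$ be the window of $0$. By (2.5) and (3.1),
$$e_1+(Y-\sigma)/X_{n_1}=O(\epsilon).$$
Thus $Y$ is not small. It follows that $j_0<3M+4$ and that $r=r_{-j_0}$ is not $1$. So $Y=\omega\delta^Ne_2$, where $\omega\in\Gamma$, $N=3j_0-8M-10$ and $e_2=1+O(\delta)+O(x_{-j_0}-r)$. Taking logarithms, we obtain
$$\log\omega(\tau)+\log(-\delta^N)-L_{n_1}+\log\frac{e_2}{e_1-\sigma/X_{n_1}}=2\pi\sqrt{-1}\,m+O(\epsilon),\eqno(4.1)$$
where the integer $m$ is uniformly bounded. We will show that this equation nearly determines $\tau$, once a limited part of the itinerary is known.

Define a weight by
$$\varpi(n)=|\delta|^{(-j_0-n)/10}\ \ (n<-j_0),\qquad \varpi(n)=1\ \ (-j_0\le n\le n_1),\qquad \varpi(n)=\varphi_n\varpi(n-1)\ \ (n>n_1).$$
The set $J=\{n:\varpi(n)\ge\epsilon\}$ is a finite interval with left end $-j_0-5M$. A time in $J$ is {\sl linked} if it is the successor of a time in $J$. The {\sl code} of the orbit consists of:
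\begin{itemize}
\item the numbers $j_0$ and $m$, and the interval $J$;
\item the letters at all times within distance $5M$ of $J$;
\item the bits of the linked times, and the quadrants of the other critical times in $J$.
\end{itemize}
The recorded letters determine which times are linked. Indeed, $0$ is not a successor, because it is bad. Two negative critical times in $J$ are within $5M$ of each other, so if the earlier one is resonant its window is recorded. The window of a resonant time $n\ge0$ whose successor is in $J$ lies in $J$.

\begin{lemma}
The number of codes of $M$-orbits is at most $C^M\epsilon^{-3/2}$.
\end{lemma}

\noindent{\it Proof.} There are at most $C^M$ possibilities for $j_0$, $m$, the data before time $n_1$, and the letters to the right of $J$. It remains to count the data on $J\cap[n_1,\infty)$. We cut this interval into pieces, and we call the product of the ratios $\varpi(n)/\varpi(n-1)$ over a piece its {\sl size}.

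The first piece begins at $n_1$. It contains the $q\ge1$ successors in the chain of $0$ which lie in $J$, and it stops just before the right end of the window of the last of them. It is determined by $q$, the $q$ bits, and the last value of $i$. So there are at most $4(M+q+1)2^q$ such pieces, each of size $0.6^{q-1}$.

Each later maximal chain with $q\ge1$ successors in $J$ gives a piece in the same way, but now we begin at the first time of the chain. If that time has index $M'$, the piece has size at most $|\delta|^{4M'/10}0.6^q$, and there are at most $16(M'+q+1)2^q$ possibilities. Each remaining time is a piece by itself, of size $|\delta|^{1/10}$, with at most $4d$ possibilities.

We have $2\cdot0.6^{3/2}<1$. So the sum of $({\rm size})^{3/2}$ over all possible first pieces is at most $CM$, and for small $\delta$ the sum over all possible later pieces is at most $1/2$. Hence the sum over all finite sequences of pieces of the $3/2$ power of the product of the sizes is at most $2CM$. A sequence which comes from a code has product at least $\epsilon$. \qed

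\begin{lemma}
There is a constant $C_1$ such that two $M$-orbits with the same code satisfy
$$c_0\rho\le C_1(0.51^p+|\delta|^{1/3})\rho+\epsilon^{9/10},$$
where $p$ is the number of successors in the chain of $0$ for the first orbit.
\end{lemma}

\noindent{\it Proof.} We use the weight of the first orbit. At a linked time $n$, the right end of the window is at most $\max J+1$, so Lemma 3.2(b) applies. At the other times of $J$ with $i\le4M$, the window is recorded in the code. If such a time is resonant, its index is less than $M$, so it is good for both orbits. Thus Lemma 3.2(a) applies. The remaining times of $J$, which include $0$, have $i>4M$ for both orbits. There Lemma 3.1 gives $d_n:=\Delta_n\le C|\delta|\rho+C\epsilon$. So (3.7) holds throughout $J$ if we add $C\epsilon$ to the right side and take $k_n^\pm=0$ at these last times.

Some of these inequalities refer to times outside $J$. There $\Delta$ is bounded. A successor outside $J$ which is referred to has level at most $C\log(1/\epsilon)$. To see this, note that if its predecessor is not linked, the predecessor has $i\le4M$. If the predecessor is linked, the chain begins at $0$, or else its first block lies in $J$ and so has length at most $5M$. Moreover, at most $C\log(1/\epsilon)$ positive times are linked. By (3.5), all the quantities outside $J$ are therefore at most $C\ell$, where $\ell=\log^2(1/\epsilon)$.

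Apply (3.8) to $\varpi$ and to the constant weight. It shows that, for a large constant $C'$, the sequence $C'(|\delta|^{1/3}\rho+\epsilon\ell/\varpi(n))$ satisfies the reverse inequalities on $J$. It also dominates the quantities outside $J$, where $\varpi<\epsilon$. Since $k_n^++k_n^-\le0.9$, the difference between $d_n$ and this sequence cannot have a positive maximum on $J$. Thus
$$d_n\le C'\bigl(|\delta|^{1/3}\rho+\epsilon\ell/\varpi(n)\bigr).\eqno(4.2)$$

Now iterate Lemma 3.2(b) along $n_1,n_2,\dots$, using (4.2) and (3.6) for the terms $\Delta$. At the $k$th step these terms carry a factor $0.51^{k-1}$ and occur at times of weight at least $|\delta|^{1/10}0.6^{k-1}$, so they form a convergent series. If the chain leaves $J$ at $n_{q+1}$, we stop there; the remainder $0.51^q\Lambda_{n_{q+1}}$ is at most $C\epsilon\ell$, because $0.6^q<\epsilon$. In either case,
$$\Lambda_{n_1}\le C(0.51^p+|\delta|^{1/3})\rho+C|\delta|^{-1/10}\epsilon\ell.$$
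Subtracting the equations (4.1) for the two orbits and using (1.1), we get
$$c_0\rho\le C\bigl(\Lambda_{n_1}+\Delta_{-j_0}+\Delta_0+|\delta|^{1/2}\rho+\epsilon\bigr).$$
The times $-j_0$ and $0$ have weight $1$, so (4.2) bounds their contributions. Finally $\epsilon\le|\delta|^5$, so $C|\delta|^{-1/10}\epsilon\ell\le\epsilon^{9/10}$ when $\delta$ is small. \qed
\medskip

\noindent{\it Proof of Theorem 4.1.} Choose $p_0$ with $C_10.51^{p_0}<c_0/4$. By Lemma 1.1(iii) there is a disk $D\subset D_0$ about $0$ on which the finitely many functions $\omega^{2^p}/\omega^*$, $1\le p\le p_0$, take values in a compact subset of $\bC-\{0,1\}$.

Suppose that an $M$-orbit with $\tau\in D$ has $p\le p_0$. By (4.1) we have $X_{n_1}=-\omega\delta^N(1+O(\delta^{1/2}))$. By (3.2) and (3.3), $X_{n_1}^{2^p}=\omega^*\delta^{N'}(1+O(\delta^{1/2}))$ for an integer $N'$. Hence $\omega^{2^p}/\omega^*$ equals an integer power of $\delta$ times $1+O(\delta^{1/2})$. For small $\delta$ this is impossible.

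So $p>p_0$ always. For small $\delta$, Lemma 4.3 shows that the parameters in $D$ which have an $M$-orbit with a given code lie in a disk of radius $2\epsilon^{9/10}/c_0$. Let $E_\delta$ be the part of $D$ covered by these disks, over all codes and all $M$. By Lemma 4.2 its area is at most
$$\sum_{M\ge10}C^M\bigl(|\delta|^{M/2}\bigr)^{9/5-3/2}=\sum_{M\ge10}\bigl(C|\delta|^{3/20}\bigr)^M,$$
which tends to $0$ with $\delta$. \qed

\section{Lyapunov exponents.}

Tangent vectors along an orbit correspond to solutions of
$$h'(x_n)v_n=\delta v_{n+1}+\delta^3v_{n-1}.\eqno(5.1)$$
The identities used in the proof of Lemma 3.2 hold for all nearby solutions of (1.2) on the finite interval of times concerned. We may therefore differentiate them along $v$ instead of subtracting them, and the estimates are unchanged. For an admissible orbit without bad times, this gives
$$d_n\le k_n^+d_{n+i}+k_n^-d_{n-j}\eqno(5.2)$$
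at every time $n$. Here $d_n=|\delta|^{1/3}|v_n|/|x_n-z_M|$ if $n$ is a successor of level $M$, and $d_n=|v_n|$ otherwise.
\medskip

\noindent{\it Proof of Theorem 2.} Let $\tau\in D-E_\delta$, and suppose that an ergodic invariant probability measure has no positive exponent. An unbounded orbit of a H\'enon map tends to infinity in forward or backward time [FM]. So by Poincar\'e recurrence almost every orbit is bounded. By the theorems of Birkhoff and Oseledets, we may choose a bounded orbit along which each word of the itinerary has positive frequency in both directions, and along which each solution of (5.1) grows at most subexponentially as $n\to+\infty$. This orbit is admissible, and by Theorem 4.1 it has no bad time.

If the orbit has a critical time, shift it so that $0$ is critical. Then $n-j\ge0$ in (5.2) for all $n\ge1$. This also holds if there is no critical time. Let $v$ be the solution of (5.1) with $v_0=0$ and $v_1=1$, and put $\varpi(n)=\varphi_1\cdots\varphi_n$.

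The weight $\varpi(n)$ decreases exponentially. Indeed, either every time has factor $|\delta|^{1/10}$, or the critical times have positive frequency and each has factor at most $0.6$. On the other hand, $d_n$ grows at most subexponentially. For at a successor $n$ of level $M$ we have $|x_n-z_M|\ge\frac34|\theta_M|$, and $4M-3$ is the distance to the previous critical time, which is $o(n)$.

It follows that $\varpi(n)d_n\to0$. Since $d_0=0$ and $d_1>0$, this sequence has a positive maximum at some $n\ge1$. By (5.2) and (3.8), the maximum is at most $0.9$ times itself. This contradiction proves the theorem. \qed

\bigskip
\centerline{\bf References}
\medskip

\begin{enumerate}
\item[{[ABDPR]}] M. Astorg, X. Buff, R. Dujardin, H. Peters and J. Raissy, A two-dimensional polynomial mapping with a wandering Fatou component. Ann.\ of Math.\ 184 (2016), 263--313.

\item[{[AA]}] S. Aubry and G. Abramovici, Chaotic trajectories in the standard map. The concept of anti-integrability. Physica D 43 (1990), 199--219.

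\item[{[BS]}] E. Bedford and J. Smillie, Polynomial diffeomorphisms of $\bC^2$. II. Stable manifolds and recurrence. J. Amer.\ Math.\ Soc.\ 4 (1991), 657--679.

\item[{[BSU]}] E. Bedford, J. Smillie and T. Ueda, Parabolic bifurcations in complex dimension 2. arXiv:1208.2577.

\item[{[BC]}] M. Benedicks and L. Carleson, The dynamics of the H\'enon map. Ann.\ of Math.\ 133 (1991), 73--169.

\item[{[BB]}] P. Berger and S. Biebler, Emergence of wandering stable components. J. Amer.\ Math.\ Soc.\ 36 (2023), 397--482.

\item[{[CV]}] E. Colli and E. Vargas, Non-trivial wandering domains and homoclinic bifurcations. Ergodic Theory Dynam.\ Systems 21 (2001), 1657--1681.

\item[{[FM]}] S. Friedland and J. Milnor, Dynamical properties of plane polynomial automorphisms. Ergodic Theory Dynam.\ Systems 9 (1989), 67--99.

\item[{[GS]}] N. Gavrilov and L. Shilnikov, On three-dimensional dynamical systems close to systems with a structurally unstable homoclinic curve. I. Math.\ USSR-Sb.\ 17 (1972), 467--485.

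\item[{[J]}] M. Jakobson, Absolutely continuous invariant measures for one-parameter families of one-dimensional maps. Comm.\ Math.\ Phys.\ 81 (1981), 39--88.

\item[{[KS]}] S. Kiriki and T. Soma, Takens' last problem and existence of non-trivial wandering domains. Adv.\ Math.\ 306 (2017), 524--588.

\item[{[LP]}] M. Lyubich and H. Peters, Classification of invariant Fatou components for dissipative H\'enon maps. Geom.\ Funct.\ Anal.\ 24 (2014), 887--915.

\item[{[Mi]}] J. Milnor, {\sl Dynamics in One Complex Variable}, third edition. Princeton University Press, 2006.

\item[{[PT]}] J. Palis and F. Takens, Hyperbolicity and the creation of homoclinic orbits. Ann.\ of Math.\ 125 (1987), 337--374.

\item[{[PV]}] H. Peters and L. Vivas, Polynomial skew-products with wandering Fatou-disks. Math.\ Z. 283 (2016), 349--366.

\item[{[Su]}] D. Sullivan, Quasiconformal homeomorphisms and dynamics. I. Solution of the Fatou--Julia problem on wandering domains. Ann.\ of Math.\ 122 (1985), 401--418.
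\end{enumerate}

\end{document}
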